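\documentclass[10pt]{amsart}
\usepackage{times,amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hol}{\operatorname{hol}}

\begin{document}
\title[Finitely many thin origamis in $\cH(4)$]{Only finitely many origamis in $\cH(4)$ have thin Kontsevich--Zorich monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all but finitely many origamis in the stratum $\cH(4)$ have arithmetic Kontsevich--Zorich monodromy. This answers a question of Hubert and Matheus. For every $g\geq 3$, we also prove that the origamis in $\cH^{odd}(2g-2)$ whose monodromy is not of finite index in $Sp(2g-2,\Z)$ lie in finitely many proper affine invariant submanifolds.
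\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The affine homeomorphisms of an origami\footnote{A translation surface tiled by unit squares. All our origamis have a single zero and are reduced: their periods generate $\Z^2$.} $X$ of genus $g$ act on the kernel $H_1^{(0)}(X)$ of the holonomy map $H_1(X,\Q)\to\Q^2$. This kernel is a symplectic space of dimension $2g-2$, and the image $\Gamma(X)$ of the action is the (non-tautological part of the) Kontsevich--Zorich monodromy of $X$. Up to conjugacy, it depends only on the $SL(2,\Z)$-orbit of $X$. Sarnak \cite{Sa} asked how often such groups are arithmetic and how often they are thin.\footnote{That is, of finite or of infinite index in the integral points of their Zariski closure.}

For whole components of strata, the monodromy is arithmetic \cite{AMY,Gu}. The same holds for origamis of genus $2$, by an argument of M\"oller (see Appendix B of \cite{B+}). Hubert and Matheus \cite{HM} gave an example in genus $3$ where $\Gamma(X)$ has finite index in $Sp(4,\Z)$, and they asked whether all but finitely many origamis in $\cH(4)$ have arithmetic monodromy. Bonnafoux et al.\ \cite{B+} then found infinite families of arithmetic examples in $\cH(4)$. These account for at least one eighth of the orbits if a conjecture of Delecroix and Leli\`evre holds; the case of the Prym locus was left open there. Further examples, in genera $4$ to $6$, appear in \cite{B+,KM,GS}.

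Our main result gives a positive answer to the question of Hubert and Matheus.

\begin{theorem}\label{t.A}
All but finitely many origamis in $\cH(4)$ have arithmetic Kontsevich--Zorich monodromy. More precisely, with finitely many exceptions, $\Gamma(X)$ is commensurable to $SL(2,\Z)\times SL(2,\Z)$ if $X$ lies in the Prym locus, and it has finite index in $Sp(H_1^{(0)}(X,\Z))$ otherwise.
\end{theorem}

Outside the Prym locus, this is a consequence of a statement valid in every genus.

\begin{theorem}\label{t.B}
Let $\cH$ be $\cH^{hyp}(4)$ or $\cH^{odd}(2g-2)$, $g\geq3$. There is a finite union of proper affine invariant submanifolds of $\cH$ outside which every origami $X$ has $\Gamma(X)$ of finite index in $Sp(H_1^{(0)}(X,\Z))$.
\end{theorem}

\begin{corollary}\label{c.C}
For each $g\geq3$, only finitely many origamis in $\cH^{odd}(2g-2)$ have a monodromy which is thin and Zariski dense in $Sp(2g-2)$.
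\end{corollary}

\begin{remark}
No condition is imposed on the number of squares, and no classification of orbits is assumed except in the Prym locus. On the other hand, our proof gives no bound on the number of exceptions.
\end{remark}

We use the arithmeticity criterion of Singh and Venkataramana \cite{SV}, as \cite{B+} did. It calls for an exact coincidence between Dehn multitwists, which the equidistribution theorem of Eskin--Mirzakhani--Mohammadi \cite{EMM} cannot detect by itself. We therefore use equidistribution only to cut the origami into tori and cylinders whose periods have greatest common divisors of size $N^{o(1)}$, where $N$ is the number of squares. This leaves enough room for a bounded number of explicit moves, selected by a sieve, which end at a surface where the coincidence can be read off. The decompositions are configurations of Eskin--Masur--Zorich \cite{EMZ}. The moves are modelled on McMullen's butterfly moves \cite{Mc}, which he also combined with a sieve.

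Section \ref{s.pres} describes the decompositions and the moves. Section \ref{s.models} computes enough of the monodromy of certain model origamis to apply the criterion. Section \ref{s.search} finds a model in every sufficiently generic orbit. Section \ref{s.arith} deduces the theorems and treats the Prym locus.

\section{Two presentations of origamis}\label{s.pres}

\subsection{Slit tori}
Let $\Lambda\subset\R^2$ be a lattice of covolume $A$. If the segment $[0,u]$ embeds in $\R^2/\Lambda$, we let $T(\Lambda,u)$ be the torus cut along it. If $r\in\Lambda$ is primitive and $0<u\wedge r<A$, then $T(\Lambda,u)$ is the union of a parallelogram spanned by $u$ and $r$ and of a cylinder $D(r)$. The cylinder has circumference $r$ and area $A-u\wedge r$, and it joins the two sides parallel to $r$.

For $u\in\Z^2\setminus\{0\}$ and $\Lambda\subset\Z^2$, let $d(u,\Lambda)$ be the positive generator of $u\wedge\Lambda$. If $\gcd(u)$ is the greatest common divisor of the entries of $u$, then
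\begin{equation}\label{e.div}
d(u,\Lambda)\ \text{ divides }\ A\cdot\gcd(u).
\end{equation}
The lines in a primitive direction $\theta$ through the corners of the squares cut an origami into \emph{strips}, i.e., cylinders of height one. The torus $\R^2/\Lambda$ has $d(\theta,\Lambda)$ strips.

\subsection{Chains in $\cH^{odd}(2g-2)$}
Put $k=g-1$. Take a cylinder with circumference $v$ and crossing vector $c$, of area $A_0=v\wedge c>0$, and slit tori $T(\Lambda_1,v),\dots,T(\Lambda_k,v)$. Glue these pieces cyclically along their boundary segments. We call the result a \emph{chain}. It has a single zero and genus $g$. Choose bases $(\nu_i,r_i)$ of $\Lambda_i$ with $\nu_i\wedge r_i=A_i>0$. The tuple $(v,c,\nu_1,r_1,\dots,\nu_k,r_k)$ is a \emph{presentation} of the surface. It lists the periods of a symplectic basis of homology, which we denote by the same letters.

Suppose that $0<v\wedge r_i<A_i$ for all $i$, and put $c_0=c+\sum r_i$. The cylinder and the $k$ parallelograms form a \emph{central torus} with lattice $\Lambda_0=\langle v,c_0\rangle$. This torus is slit along the polygonal path $r_1,\dots,r_k$, and $D(r_i)$ is inserted in the $i$-th slit. Let $(v',c_0')$ be another positive basis of $\Lambda_0$ such that
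\[
v'\wedge r_i>0\quad\text{for all } i,\qquad \sum v'\wedge r_i<v\wedge c_0 .
\]
Cutting the central torus in the direction $v'$ through the vertices of the path gives a new presentation of the same surface:
\begin{equation}\label{e.slide}
v',\qquad c'=c_0'-\sum r_i,\qquad (\nu_i+v'-v,\ r_i).
\end{equation}
We call this change a \emph{slide}.

The classes $v,c_0,\nu_i,r_i$ are represented by simple curves of winding number zero, so the spin form $q$ takes the value $1$ on them. Hence $q(c)=k+1$, and the Arf invariant is $k+(k+1)=1$. Chains are not hyperelliptic: an involution acting by $-1$ on homology would preserve each of the $k+1\geq3$ pieces while reversing their cyclic order. By \cite{KZ}, chains lie in $\cH^{odd}(2g-2)$.

\subsection{Parallelograms in $\cH^{hyp}(4)$}
Take a parallelogram $\Pi$ spanned by $u$ and $s$, of area $\delta=u\wedge s>0$. Join its two sides $u$ through $T(\Lambda,u)$, and its two sides $s$ through $T(L,s)$. The result has genus $3$ and a single zero. The rotation by $\pi$ about the centre of $\Pi$ has $8$ fixed points, so the surface lies in $\cH^{hyp}(4)$. Choose bases of $\Lambda$ and $L$ with $\nu\wedge r=A>0$ and $r'\wedge\nu'=B>0$. The tuple $(u,s,\nu,r,r',\nu')$ is a \emph{presentation}, and it again lists the periods of a symplectic basis. The total area is $\delta+A+B$.

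If $0<u\wedge r<A$, then $\Pi$ and the parallelogram spanned by $u$ and $r$ form a central torus with lattice $\langle u,r+s\rangle$. It is slit along the closed path $r,s$. Cutting it in another direction gives, for $n\in\Z$, the \emph{left slide}
\[
u\mapsto u'=u+n(r+s),\qquad \nu\mapsto\nu+n(r+s),
\]
which is allowed when $u'\wedge r>0$ and $u'\wedge s>0$. It changes $(\delta,A,B)$ into $(\delta+n\,r\wedge s,\ A-n\,r\wedge s,\ B)$.

A reflection exchanges the roles of $(u,\Lambda)$ and $(s,L)$. Thus, if $0<r'\wedge s<B$, there is a \emph{right slide}, which adds $n(r'+u)$ to $s$ and to $\nu'$.

Let $Z\in\cH(2)$ be the surface obtained by removing $T(\Lambda,u)$ and gluing the two sides $u$ of $\Pi$ together. Suppose that all vectors are integral and that $u=(m,0)$. Write $e=d(u,L)$. A horizontal closed geodesic of $\R^2/L$ has length $mB/e$, and it crosses the slit $j$ times for some $j$ with $|\delta-je|<e$. So the horizontal closed leaves of $Z$ have integral lengths
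\begin{equation}\label{e.len}
\frac{B+je}{e/m},\qquad |\delta-je|<e .
\end{equation}
Put $U_\sigma(x,y)=(x+\sigma y,y)$. If $\sigma$ is a multiple of these lengths, then $U_\sigma$ acts on $Z$ as a multitwist. Hence $U_\sigma X$ is presented by the same $u,s,L$, with $\Lambda$ replaced by $U_\sigma\Lambda$.

\subsection{The group generated by the moves}
Forget the inequalities for a moment. Slides and changes of basis in the slit tori then generate a subgroup $\cG$ of $Sp(2g,\Z)$, acting on tuples. It is generated by the transvections along the classes
\[
v,\ c_0,\ \nu_i,\ r_i\quad\text{(chains)},\qquad r,\ \nu,\ r+s,\ r'+u,\ \nu',\ r'\quad\text{(parallelograms)}.
\]
We call these transvections the \emph{generators}. In both cases the classes form a basis. The intersection graph is a tree containing $E_6$ in the first case, and it is $A_6$ in the second. By A'Campo \cite{AC} and Janssen \cite{Ja}, $\cG$ contains the principal congruence subgroup of level $2$, and for chains its reduction modulo $2$ is the orthogonal group of $q$.

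The \emph{type} of a chain is the multiset of the values of
\begin{equation}\label{e.type}
q^*(\varphi)=\#\{i:\varphi(\Lambda_i)\ne0\}+\varphi(c)+(k+1)\varphi(v)+\varphi(v)\varphi(c)\in\F_2
\end{equation}
on the three non-zero linear forms $\varphi$ on $\F_2^2$. Here $q^*$ is the form dual to $q$. The three values add up to the area $N$, so the type is $\{1,1,N\}$ or $\{0,0,N\}$ modulo $2$.

For a parallelogram presentation, consider the seven vectors
\[
u+s;\qquad u+r,\ u+\nu,\ u+r+\nu;\qquad s+r',\ s+\nu',\ s+r'+\nu'
\]
modulo $2$. They determine the tuple modulo $2$, they add up to zero, and the six generators act on them as transpositions generating $S_7$. The \emph{type} is $(n_0;n_1,n_2,n_3)$, where $n_0$ counts the zero vectors and $n_1\geq n_2\geq n_3$ count the three non-zero values.\footnote{This is the invariant of Kani and of Hubert--Leli\`evre \cite{HL}, which records the positions of the Weierstrass points.} Since $n_1\equiv n_2\equiv n_3$ modulo $2$ and $n_2>0$, there are seven types. They are listed in Table \ref{tab}.

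\begin{lemma}\label{l.witt}
Let $q_0$ be even. Two tuples modulo $q_0$ which generate $(\Z/q_0)^2$ and have the same area and the same type are equivalent under $\cG\times SL(2,\Z)$.
\end{lemma}

\begin{proof}
View a tuple as a pair $(x_1,x_2)$ of cohomology classes, whose product is the area. Modulo $2$, use Witt's theorem for $q^*$ or the action of $S_7$. Modulo an odd prime, use Witt's theorem for the symplectic form. To pass from $p^j$ to $p^{j+1}$, we need a symmetric bilinear form $b$ over $\F_p$ with prescribed $b(x_1,\cdot)$ and $b(x_2,\cdot)$. The only obstruction is the relation $b(x_1,x_2)=b(x_2,x_1)$, and it expresses the equality of areas. These corrections are realized in the subgroup of level $2$ by strong approximation.
\end{proof}

\section{The Kontsevich--Zorich monodromy of the models}\label{s.models}

For a class $\gamma$, we write $\gamma^2$ for the map $x\mapsto\langle x,\gamma\rangle\gamma$, so that a Dehn twist acts as $\exp(\gamma^2)$. We write $\gamma^0$ for the orthogonal projection of $\gamma$ to $H_1^{(0)}$. Then
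\[
\langle\gamma_1^0,\gamma_2^0\rangle=\langle\gamma_1,\gamma_2\rangle-\frac{\hol\gamma_1\wedge\hol\gamma_2}{N}.
\]
The cores of all the strips in one direction add up to a class whose projection is zero.

\subsection{An arithmeticity criterion}
Part (a) of the next lemma is a known form of the criterion of Singh and Venkataramana (see \cite[Lemma 1]{BDN} and \cite[Proposition 4.1]{MS}). The idea of part (b) also comes from \cite{SV}.

\begin{lemma}\label{l.SV}
Let $\Omega$ be an integral symplectic form of rank at least $4$, and let $\Gamma\subset Sp_\Omega(\Z)$ be Zariski dense. Then $\Gamma$ has finite index in each of the following cases.
\begin{itemize}
\item[(a)] $\Gamma$ contains transvections along independent orthogonal vectors $a,b$.
\item[(b)] $\Gamma$ contains $\exp(t_1\gamma_1^2)$ and $\exp(t_2\gamma_2^2)$, where the $\gamma_i$ are rational and $\kappa:=t_1t_2\,\Omega(\gamma_1,\gamma_2)^2\in\{1,2,4\}$.
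\end{itemize}
\end{lemma}

\begin{proof}
Theorem 1.2 of \cite{SV} gives finite index if $\Gamma$ contains three transvections with the following properties: their directions span a non-isotropic space $W$ of dimension $3$, and their restrictions to $W$ generate a group which meets the unipotent radical of $Sp(W)$ non-trivially.

(a) By Zariski density, $\Gamma$ contains a transvection along a vector $c$ which is orthogonal neither to $a$ nor to $b$. Let $W$ be the span of $a,b,c$. Modulo the radical of $W$, the vectors $a$ and $b$ are parallel. So some product $T_a^iT_b^j$ with $(i,j)\ne(0,0)$ is trivial modulo the radical. It fixes the radical and it moves $c$.

(b) The two transvections act trivially on the orthogonal of the plane $P$ spanned by $\gamma_1,\gamma_2$. On $P$, they generate a conjugate of $\Gamma_1(\kappa)\subset SL(2,\Z)$. Hence $\Gamma$ contains a transvection along every rational line of $P$. Take a transvection in $\Gamma$ along some $c\notin P\cup P^\perp$, and apply (a) to $c$ and its component in $P$.
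\end{proof}

\subsection{Two small cylinders}
Directions with two cylinders yield transvections, as in \cite{B+}. We need their exact exponents.

\begin{lemma}\label{l.two}
Let $D_1,D_2$ be disjoint cylinders of $X$ in primitive directions $\theta_1,\theta_2$ with $|\theta_1\wedge\theta_2|=1$. Suppose that $D_i$ consists of $h_i$ strips of circumference $w_i\theta_i$, and that its complement is a single strip. If $h_1h_2w_1^2w_2^2\in\{1,2,4\}$, then $\Gamma(X)$ satisfies the hypothesis of Lemma \ref{l.SV}(b).
\end{lemma}

\begin{proof}
Let $\gamma_i$ be the core of $D_i$. The other strip has length $N-w_ih_i$, and its core projects to $-h_i\gamma_i^0$. Twist $h_i(N-w_ih_i)$ times in $D_i$ and $w_i$ times in the other strip. This multitwist is affine, and it acts on $H_1^{(0)}$ as $\exp(h_iN(\gamma_i^0)^2)$. Finally, $\langle\gamma_1^0,\gamma_2^0\rangle=\pm w_1w_2/N$.
\end{proof}

\subsection{One large cylinder}\label{ss.long}
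Slit the torus $\R^2/\langle(N,0),(0,1)\rangle$ along a horizontal segment $J$ of length $|J|<N/2$, and reglue the banks by a permutation of the unit subintervals of $J$. Assume that the result $X$ lies in $\cH(4)$ and that exactly two vertical cylinders meet $J$. Let $w_1,w_2$ be their circumferences and $a_1,a_2$ their areas, so that $a_1+a_2=|J|$.

Consider the directions $\lambda_1=(0,1)$ and $\lambda_2=(N,2)$. Each $\lambda_j$ is the holonomy of a closed geodesic of the torus that avoids $J$, and we use the same letter for its class. In both directions, a leaf that leaves $J$ returns to the same point of the other bank. So the cylinders in the direction $\lambda_j$ have classes and areas
\[
(w_i\lambda_j+n_i,\ ja_i)\quad(i=1,2),\qquad (\lambda_j,\ N-j|J|).
\]
Here $n_i\in H_1^{(0)}$ is carried by a neighbourhood of the slit, and it \emph{does not depend on $j$}. The classes $n_1,n_2$ are orthogonal. They are independent, because parallel cylinders have independent cores when there is only one zero. Put
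\[
E=\sum\frac{a_i}{w_i^2}\,n_i^2,\qquad \ell=\sum\frac{a_i}{w_i}\,n_i .
\]
Summing the cores of all strips gives $\lambda_j^0=-j\ell/N$. Now twist $t\cdot\text{area}/w^2$ times in each cylinder of circumference $w\lambda_j$, where $t$ makes these numbers integral. This multitwist is affine. Expanding the squares, we find that it acts on $H_1^{(0)}$ as
\begin{equation}\label{e.long}
\exp\Big(tj\Big(E-\frac jN\,\ell^2\Big)\Big).
\end{equation}

\begin{lemma}\label{l.long}
In this situation, $\Gamma(X)$ satisfies the hypothesis of Lemma \ref{l.SV}(a).
\end{lemma}

\begin{proof}
The maps $E$ and $\ell^2$ commute. By \eqref{e.long}, $\Gamma(X)$ contains the exponentials of non-zero multiples of $\ell^2$ and of
\[
E-\frac{\ell^2}{|J|}=\frac{a_1a_2}{|J|}\Big(\frac{n_1}{w_1}-\frac{n_2}{w_2}\Big)^2. \qedhere
\]
\end{proof}

\subsection{The models}\label{ss.models}
A \emph{model} is an origami to which Lemma \ref{l.two} or Lemma \ref{l.long} applies, up to the action of $SL(2,\Z)$. We will use three kinds.

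\smallskip\noindent\emph{Chain models.} Let $h\in\{1,2\}$ and $v=(1,0)$. Put $y_i=A_i-h$ for $i=1,2$, and
\[
S=N-\sum_{i=1}^kA_i+(k-1)(y_1+y_2).
\]
Assume that $r_i=(x_i,y_i)$ for $i=1,2$, with $y_i>0$ and $r_1\wedge r_2=1$. Assume that $r_j=r_1+r_2$ and $y_1+y_2<A_j$ for $j\geq3$. Assume finally that $\gcd(y_1y_2,S)=1$.

The central torus has area $S$, and $d(r_i,\Lambda_0)=\gcd(y_i,Sx_i)=1$ for $i=1,2$. So it is a single strip in the direction $r_i$. For $j\ne i$ we have $|r_i\wedge r_j|=1$, so this strip crosses the $j$-th slit once and absorbs $D(r_j)$. Thus Lemma \ref{l.two} applies to $D(r_1)$ and $D(r_2)$, which have height $h$.

\smallskip
The other models are parallelograms with $u=(1,0)$ and $s=(0,1)$, so that $N=1+A+B$.

\smallskip\noindent\emph{Model I.} Here $\Lambda=\langle(A,0),(0,1)\rangle$, $A>N/2+1$ and $d((1,1),L)=1$. In the direction $(1,1)$, each of the tori $\R^2/\Z^2$, $\R^2/\Lambda$, $\R^2/L$ is a single strip, and each slit is crossed once. So $X$ is a single strip. The vertical direction has three cylinders, one of which has circumference $1$ and area $A-1>N/2$. After the shear which fixes $s$ and makes $(1,1)$ horizontal, we are in the situation of \S\ref{ss.long}.

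\smallskip\noindent\emph{Model II$(w,h,h')$.} Here $(w,h,h')$ is $(1,1,1)$, $(1,2,2)$ or $(2,1,1)$. Put
\[
r'=(B-h',1),\qquad b=A/w-h,\qquad a=1+b(B-h'),\qquad \lambda=(a,b),
\]
so that $\lambda\wedge r'=1$. Take $L=\langle(B,0),r'\rangle$. Take $\Lambda=\langle\lambda,Ar'\rangle$ if $w=1$, and $\Lambda=\langle2\lambda,\lambda+\frac A2r'\rangle$ if $w=2$. Assume that $b>0$, that $B>h'$, and that
\begin{equation}\label{e.II}
\gcd(b-1,\,B-h'+1)=1 .
\end{equation}
The cylinders $D(r')\subset T(L,s)$ and $D(w\lambda)\subset T(\Lambda,u)$ are disjoint, of heights $h'$ and $h$. The complement of $D(r')$ is a single strip, because $d(r',\Lambda)=1$ and the slit $u$ is crossed once.

In the direction $\lambda$, the strips outside $D(w\lambda)$ cut $s$ into $a$ intervals. Crossing $\Pi$ rotates these intervals by $b$. Crossing $T(L,s)$ rotates them by $b(B-h')\equiv-1$ modulo $a$, and absorbs $D(r')$. The composite rotation is cyclic by \eqref{e.II}. So Lemma \ref{l.two} applies.

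\smallskip
A lattice of index $2^jB'$ with $B'$ odd is determined by its \emph{$2$-part} $L+2^j\Z^2$ and its \emph{odd part} $L+B'\Z^2$. In Model I, we always choose the odd part of $L$ to contain $(1,-1)$. We choose its $2$-part to contain $u$ in row 1 of Table \ref{tab}, and $s$ in row 4. In row 7, we take $A\equiv2$ modulo $4$. With these choices, Table \ref{tab} shows that every type occurs. In each row, $d(u,\Lambda)$, $d(u,L)$ and $d(s,L)$ are powers of $2$, and the gcd in \eqref{e.II} is odd when it is relevant.

\begin{table}[h]
\begin{tabular}{c|c|c|c|c}
 & type & $\Lambda$ mod $2$ & $L$ mod $2$ & model\\ \hline
1 & $(0;5,1,1)$ & $\langle(0,1)\rangle$ & $\langle(1,0)\rangle$ & I\\
2 & $(2;3,1,1)$ & $\F_2^2$ & $\F_2^2$ & I\\
3 & $(1;4,2,0)$ & $\langle(0,1)\rangle$ & $\F_2^2$ & I\\
4 & $(3;2,2,0)$ & $\F_2^2$ & $\langle(0,1)\rangle$ & I\\
5 & $(1;2,2,2)$ & $\F_2^2$ & $\langle(1,1)\rangle$ & II$(1,1,1)$\\
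6 & $(4;1,1,1)$ & $\langle(1,0)\rangle$ & $\langle(0,1)\rangle$ & II$(1,2,2)$\\
7 & $(0;3,3,1)$ & $\langle(0,1)\rangle$ & $\langle(1,1)\rangle$ & II$(2,1,1)$
\end{tabular}
\smallskip
\caption{The seven types. The entry $\F_2^2$ means that the index is odd.}\label{tab}
\end{table}

\section{Generic orbits contain a model}\label{s.search}

Let $\cH$ be as in Theorem \ref{t.B}. Throughout this section, we fix a sequence of origamis whose Teichm\"uller curves equidistribute in $\cH$. In particular, $N\to\infty$. We pass to subsequences freely.

\begin{proposition}\label{p.main}
Along a subsequence, the $SL(2,\Z)$-orbits of these origamis contain a model.
\end{proposition}

A quantity is \emph{small} if its absolute value is at most $N^{o(1)}$. An \emph{$M$-number} is an integer all of whose prime factors divide $M$. Two integers are \emph{coprime outside $M$} if their gcd is an $M$-number. We recall that an integer of size $N^{O(1)}$ has $O(\log N/\log\log N)$ prime factors, and that its number of divisors is at most $\exp O(\log N/\log\log N)$.

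\subsection{Three lemmas}
The first lemma is our only use of equidistribution. It plays the role of Ekedahl's sieve \cite{Ek}, which does not apply directly because an orbit might be very sparse.

\begin{lemma}\label{l.soft}
Let $U$ be a non-empty open $GL^+(2,\R)$-invariant set of real presentations. Consider finitely many pairs $(F,G)$, where $F$ is the wedge product of two distinct entries of a presentation, and $G$ is a sum of such products which is not proportional to $F$. Then our origamis have presentations in $U$ for which all the integers $\gcd(F,G)$ are small.
\end{lemma}

\begin{proof}
For $Y\in\cH$, let $R(Y)$ be the set of symplectic bases of $H_1(Y,\Z)$ which come from presentations in $U$. It is invariant under parallel transport along $GL^+(2,\R)$-orbits. By ergodicity, it is non-empty for almost every $Y$.

We claim that $R(Y)$ is almost surely Zariski dense among all symplectic bases. Its closure is defined over $\Q$, so there are only countably many possibilities for it. By ergodicity, it equals a fixed variety in a suitable measurable integral trivialization. The Kontsevich--Zorich cocycle then takes values in the stabilizer $\mathbf S$ of this variety, which is a $\Q$-group. By \cite[Theorem 1.2]{EFW}, the algebraic hull of the cocycle is the stabilizer of the tautological plane, a maximal connected subgroup of $Sp(2g)$. If $\mathbf S\ne Sp(2g)$, its identity component thus preserves a unique plane, and this plane is rational. The tautological plane would then be almost surely rational, which is absurd. This proves the claim.

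Fix such a $Y$. The wedge products of the periods of a basis are the Pl\"ucker coordinates $\mathbf p$ of a point of the Grassmannian of $2$-planes, whose dimension we call $\rho$. Each basis turns a pair $(F,G)$ into a pair of linear forms in $\mathbf p$. Their common zero set has codimension $2$, since the coordinate ring of the Grassmannian is factorial. It contains neither of the two $Sp(2g)$-orbits. Given $n$, the claim therefore lets us choose $n$ bases in $R(Y)$, one after another, so that any $\rho+1$ of the zero sets $\{F_j=G_j=0\}$ have empty intersection. We do this for all the pairs at once.

The forms of degree $D$ on the Grassmannian make up a space of dimension of order $D^\rho$, in which the ideal $(F_j,G_j)$ has codimension $O(D^{\rho-2})$. So some non-zero rational form $P$ of degree $D=O(\sqrt n)$ lies in all $n$ ideals. Choose a small open set $V$ near $Y$ on which $P\neq0$ and the $n$ bases still come from presentations in $U$.

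Eventually our Teichm\"uller curves meet $V$. There the vector $\mathbf p$ of the origami is integral, primitive and of size $O(N)$. Put $e_j=\gcd(F_j(\mathbf p),G_j(\mathbf p))$. Each $e_j$ divides a fixed multiple of $P(\mathbf p)\ne0$. By the Nullstellensatz, the gcd of any $\rho+1$ of the $e_j$ divides a fixed integer. Hence $\prod_je_j=O(N^{\rho D})$. Multiplying over the pairs, we find one basis for which all the gcds are at most $N^{O(1/\sqrt n)}$ when $N$ is large. Now let $n$ tend to infinity slowly.
\end{proof}

\begin{lemma}\label{l.sieve}
For each constant $C$, there is a small integer $K=K(N)$ with the following property. Let $f_1,\dots,f_C$ be affine maps from $\Z$ to powers of $\Z$, and let $R_j$ be non-zero integers with $|R_j|\leq N^C$. Let the \emph{content} $c_j$ be the gcd of $R_j$ and the coefficients of $f_j$. Let $D_j(n)$ be the gcd of $R_j$ and the entries of $f_j(n)$. Take at least $K$ consecutive terms of a progression modulo $M$.
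\begin{itemize}
\item[(a)] All but a proportion $o(1)$ of these terms satisfy $D_j(n)\leq c_jMK$ for all $j$.
\item[(b)] If all primes up to $2C$ divide $M$, then for one of these terms each $D_j(n)$ is a $c_jM$-number and is at most $c_jMK$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D$ divide $R_j$. The integers $n$ with $D\mid f_j(n)$ form the empty set or a class modulo an integer at least $D/c_j$. If $D>c_jMK$, they make up a proportion at most $2/K$ of our terms. So the proportion of exceptions in (a) is at most $2/K$ times the total number of divisors of the $R_j$.

In (b) we must also avoid at most $C$ classes modulo each prime $p\nmid M$ dividing $\prod R_j$. Let $\omega$ be the number of these primes. By inclusion--exclusion, at least $K\prod(1-C/p)-(C+1)^\omega$ out of $K$ consecutive terms do so, and the product is at least $(\log N)^{-O(1)}$. Both claims follow with $K=\lceil\exp(C'\log N/\log\log N)\rceil$ and $C'$ large.
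\end{proof}

The constant $C$ will depend only on $g$.

\begin{lemma}\label{l.shear}
Let $\Lambda=\langle(W,0),(t,\eta)\rangle\subset\Z^2$. Let $M$ divide $Q$, and let $\eta$ be a $Q$-number. Let $r^0\in\Lambda$ be primitive modulo $Q$. Then there are integers $x^0,b^0$ and a $Q$-number $Q'\leq Q^2\eta$, divisible by $Q$, with the following property.

Suppose that $x\equiv x^0$ and $b\equiv b^0$ modulo $Q'$, and that $b$ and $xW$ are coprime outside $Q$. Then $(x,b\eta)=U_\sigma r$ for some $\sigma\in Q\Z$ and some primitive $r\in\Lambda$ with $r\equiv r^0$ modulo $Q\Lambda$. Changing $\sigma$ by a multiple of $MW$ changes neither $U_\sigma\Lambda$ nor the class of $r$ modulo $M\Lambda$.
\end{lemma}

\begin{proof}
We may assume that $r^0=a^0(W,0)+b^0(t,\eta)$ with $1\leq b^0\leq Q$. Put $x^0=a^0W+b^0t$ and $Q'=Q\eta b_Q$, where $b_Q$ is the largest $Q$-number dividing $b^0$. We must solve $x=aW+bt+\sigma b\eta$ with $a\equiv a^0$ and $\sigma\equiv0$ modulo $Q$. This is possible because $\gcd(QW,Qb\eta)$ divides $Q'$, which divides $x-a^0W-bt$. A common prime factor of $a$ and $b$ would divide $x$ but not $Q$, so $r$ is primitive. The last claim is immediate.
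\end{proof}

\subsection{The common scheme}
Fix a large constant $P_0$, and let $q_0$ be $2^7$ times the product of the odd primes up to $P_0$. For each kind of presentation, we will define when it is \emph{flexible}, when it is \emph{$M$-flexible}, and when it is \emph{good} at a prime. A flexible presentation will be $M$-flexible for some small multiple $M$ of $q_0$. Goodness at $p$ will mean that $p$ divides none of a fixed list of gcds. Each of these gcds involves a quantity of the form ``a wedge product, or a sum of two, plus a constant'', which is non-constant on the generating tuples of given area. We will prove the following for every $M$-flexible presentation $\mathbf x$.
\begin{itemize}
\item[(S1)] For every generator $\tau$ and every $t\in\Z$, the orbit contains an $M$-flexible presentation congruent to $\tau^t\mathbf x$ modulo $M$.
\item[(S2)] The orbit contains an $M$-flexible presentation which is congruent to $\mathbf x$ modulo $M$ and is good at all primes not dividing $M$.
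\end{itemize}

\begin{lemma}\label{l.reach}
Assume (S1) and (S2), and suppose that the orbit contains a flexible presentation. Let $\mathbf x^\circ$ be a generating tuple modulo $q_0$ with the same area and type. Then the orbit contains a flexible presentation which is congruent to $\mathbf x^\circ$ modulo $q_0$ and is good at all primes $p>P_0$.
\end{lemma}

\begin{proof}
The group $\cG$ is Zariski dense. So there is a fixed word such that $(t_j)\mapsto\prod\tau_{i_j}^{t_j}$ is a dominant map to $Sp(2g)$, and this map remains dominant modulo $p>P_0$. Apply the word to a generating tuple modulo $p$. Goodness of the result follows from the non-vanishing of a non-zero polynomial of bounded degree in the $t_j$. So it holds for some $t_j\in\F_p$.

By Lemma \ref{l.witt}, after applying an element of $SL(2,\Z)$, a word of bounded length also leads to $\mathbf x^\circ$ modulo $q_0$. Concatenate the two words. By the Chinese remainder theorem, one choice of exponents works modulo $q_0$ and modulo all the primes $p>P_0$ dividing $M$. Now apply (S1) a bounded number of times, and then (S2).
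\end{proof}

\subsection{The case of $\cH^{odd}(2g-2)$}
A chain is \emph{flexible} if the numbers $d(v,\Lambda_i)$ and $\gcd(A_i,A_j)$, $1\leq i<j\leq k$, are small, and if $A_i/N\to\alpha_i$ with
\[
\alpha_0>0,\qquad 0<\alpha_1<\alpha_2,\qquad \alpha_1+\alpha_2<\alpha_3<\dots<\alpha_k .
\]
It is \emph{$M$-flexible} if these small numbers are $M$-numbers. Lemma \ref{l.soft} provides flexible chains.

Put $h=2$ if the type is $\{1,1,N\}$, and $h=1$ otherwise. Define $S$ in terms of $N$ and the $A_i$ as in \S\ref{ss.models}. The chain is \emph{good} at $p$ if $p$ divides none of the $d(v,\Lambda_i)$, and no gcd of a pair in the following list:
\begin{equation}\label{e.pairs}
\begin{gathered}
(A_i,A_j)\ \ (1\leq i<j),\qquad (A_1-h,\,A_2-h),\\
(A_1+A_2-2h,\,A_j)\ \ (j\geq3),\qquad (A_i-h,\,S)\ \ (i=1,2).
\end{gathered}
\end{equation}

\begin{proof}[Proof of (S1) and (S2)]
Prescribe modulo $M$ a change of basis in each $\Lambda_i$, and then a change of basis in $\Lambda_0$. We will realize these by an $M$-flexible chain which is good outside $M$.

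Use coordinates in which $v=(m,0)$, and write $\Lambda_i=\langle(W_i,0),(t_i,\eta_i)\rangle$. Apply Lemma \ref{l.shear} to each $\Lambda_i$, with $Q=M\prod\gcd(A_i,A_j)$ and the prescribed new $r_i$. Let $Q'$ be the product of the resulting moduli. Put
\[
K_0=Q'K\max\eta_i,\qquad Y=MK_0\lceil\log N\rceil .
\]
Choose $x_i$ in its class modulo $Q'$, with $x_i=Q'(\log N+O(1))$. Then use Lemma \ref{l.sieve} to choose $b_1,\dots,b_k$ in turn, in their classes, so that $y_i=b_i\eta_i$ lies in $(Yx_i,Yx_i+K_0]$ and the following are coprime outside $M$:
\begin{itemize}
\item $y_i$ and $x_iW_i(N-2h)\prod_{j<i}y_j$;
\item $y_j$ and $y_1+y_2$, for $j\geq3$;
\item $(k-2)(y_1+y_2)-y_3-\dots-y_k$ and $y_1y_2$, if $k\geq3$.
\end{itemize}
The $y_i$ are small, and $y_i/y_1\to1$. The lemma gives shears $\sigma_i\in Q\Z$. As $\gcd(MW_i,MW_j)$ divides $Q$, some $\sigma$ is congruent to $\sigma_i$ modulo $MW_i$ for all $i$. The map $U_\sigma$ is the identity modulo $M$. After applying it, we may take $r_i=(x_i,y_i)$, completed to a basis with the prescribed residue.

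Write $c_0=(X_0,Y_0)$. We slide to $v'=ac_0+nv$, where $a\in[1,M]$ and $n$ have the prescribed residues. We let $n$ run over $K$ terms for which the first coordinate of $v'$ lies in $aY_0/Y+[0,mMK]$. Then
\[
0<v'\wedge r_i\leq aY_0K_0/Y+mMKy_i=o(N).
\]
So the slide is allowed as soon as $\gcd(a,n)=1$, and it changes the areas by $o(N)$. We require $\gcd(a,n)=1$, and we sieve the following quantities at the same time.

By \eqref{e.slide}, $d(v',\Lambda_i')$ is the gcd of $v'\wedge r_i$ and $v'\wedge(\nu_i-v)$. These are affine functions of $n$ whose slopes have gcd $d(v,\Lambda_i)$. By \eqref{e.div}, $d(v',\Lambda_i')$ divides the fixed non-zero integer $(A_i-v\wedge r_i)(v\wedge c_0)$.

The new area $A_i'$ is affine in $n$ with slope $my_i$. So each pair in \eqref{e.pairs} is a pair of affine functions of $n$, and its gcd divides their resultant. Since $y_i/y_1\to1$, the resultants do not vanish: this uses $\alpha_i\neq\alpha_j$, $\alpha_1+\alpha_2\ne2\alpha_j$ and $S>(k-2)A_i+\alpha_0N/2$. By the choice of the $y_i$, the contents are small $M$-numbers.

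Lemma \ref{l.sieve} now gives an $n$ for which all these gcds are small $M$-numbers. Finally, we complete $v'$ to a basis of $\Lambda_0$ with the prescribed residue.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.main} for $\cH^{odd}(2g-2)$]
We define $\mathbf x^\circ$. Take $v=(1,0)$ and $c=(0,A_0)$, where $A_0$ is determined by the total area, and take $\Lambda_j=\Z^2$ for $j\geq3$.
\begin{itemize}
\item Modulo an odd $p\leq P_0$, take $\Lambda_1=\Lambda_2=\langle(y+h,0),(0,1)\rangle$ with $y\not\equiv0,-h$.
\item Modulo $2^7$, take $\Lambda_1=\Lambda_2=\Z^2$ if $h=2$. If $h=1$, take $\Lambda_1=\langle(2,0),(0,1)\rangle$ and $\Lambda_2=\langle(2,0),(1,1)\rangle$.
\end{itemize}
By \eqref{e.type}, this tuple has the right type. Lemma \ref{l.reach} gives a chain in which all $d(v,\Lambda_i)$ equal $1$ and all pairs in \eqref{e.pairs} are coprime, with one exception: $\gcd(A_1,A_2)=2$ when $h=1$. So we may take $v=(1,0)$ and $\Lambda_i=\langle(A_i,0),(t_i,1)\rangle$. When $h=1$, the difference $t_1-t_2$ is odd.

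Put $y_i=A_i-h$ for $i=1,2$, and choose $x_1,x_2$ with $x_1y_2-x_2y_1=1$. For $j\geq3$, put $(x_j,y_j)=(x_1+x_2,y_1+y_2)$. Each $y_i$ is prime to $A_i$. We have $(x_i,y_i)\in U_\sigma\Lambda_i$ if and only if
\[
\sigma\equiv x_iy_i^{-1}-t_i\pmod{A_i}.
\]
These congruences are compatible, because for $h=1$ the $y_1,y_2$ are odd and hence so is $x_1-x_2$. The sheared origami is a chain model.
\end{proof}

\subsection{The case of $\cH^{hyp}(4)$}
We refer to $d(u,\Lambda)$, $d(u,L)$, $d(s,\Lambda)$ and $d(s,L)$ as \emph{the four divisors}. A presentation is \emph{flexible} if:
\begin{itemize}
\item $\delta$ and the four divisors are small;
\item $A/N$ has a limit in $[0.6,0.7]$;
\item $\gcd(A+i,N+j)$ is small whenever $i$ and $j$ are small.
\end{itemize}
Since $N=A+B+\delta$ and $\delta$ is small, the last condition is equivalent to the same condition for $B$. The presentation is \emph{$M$-flexible} if moreover the four divisors are $M$-numbers. It is \emph{good} at $p$ if $p$ divides none of the four divisors and none of
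\begin{equation}\label{e.good}
\gcd(A+i,N+j),\qquad \gcd(B,N+j)\qquad(|i|,|j|\leq10),\qquad\gcd(\delta,B-1).
\end{equation}
Here flexible presentations do not come directly from Lemma \ref{l.soft}, and we need the following step.

\begin{lemma}\label{l.flex}
Suppose that $d(u,\Lambda)$, $e=d(u,L)$ and $\gcd(A,N)$ are small, and that $0.1\leq A/N\leq0.9$. There is $\delta_0\in(0,e]$ with the following property. Let $I\subset[1,\sqrt N]$ be an interval of at least $K$ integers. For all but $o(|I|)$ values $n\in I$, the orbit contains a presentation with the same $A$, with $\delta=\delta_0+ne$, and whose four divisors are small.
\end{lemma}

\begin{proof}
Let $u=(m,0)$, $\Lambda=\langle(W,0),(t,\eta)\rangle$ and $e=m\eta_L$. The hyperelliptic involution of $Z$ preserves $u$ and each horizontal cylinder. So the cylinder above $u$ also contains $u$ in its top boundary. Choose a new $\Pi$ which crosses this cylinder once, from $u$ to $u$. It is a simple cylinder of $Z$, so its complement is again a slit torus $T(L,s)$. The lattice $L+\Z u$ of periods of $Z\setminus u$ has not changed, so neither has $e$.

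No singular horizontal leaf meets the interior of the new $s$. Therefore $s=(s_x,\eta')$ with $0<\eta'\leq\eta_L$. Put $\delta_0=m\eta'$ and $\eta''=\eta_L-\eta'$. The surface $Z$ consists of a cylinder of circumference $w=B/\eta_L+m$ and height $\eta'$, and one of circumference $w-m$ and height $\eta''$, which is absent if $\eta''=0$. Note that $w\eta_L-m\eta''=N-A$.

Write $L=\langle(w-m,0),(x_0,\eta_L)\rangle$. For $1\leq j\leq K$, the shear $U_{jw}$ keeps $u$ and $s$, and it replaces the lattices by
\[
\Lambda_j=\langle(W,0),(t+jw\eta,\eta)\rangle,\qquad L_j=\langle(w-m,0),r'_j\rangle,\qquad r'_j=(x_0+jm\eta'',\eta_L).
\]
Changing $x_0$ by $w-m$ changes $r_j'\wedge s$ by $B\eta'/\eta_L$. If $\eta''>0$, this step is at most $B-B/\eta_L$. If $\eta''=0$, then $r'_j\wedge s$ is independent of $j$ and is not a multiple of $B$, because $s\notin L$. In both cases we can choose $x_0$ and $\varepsilon=\pm1$ such that $N^{2/3}<\varepsilon r_j'\wedge s<B$ for all $j$.

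For $n\in I$, apply the right slide with vector $\varepsilon r_j'$ and parameter $\varepsilon n$. It gives $s'=s+n(r_j'+\varepsilon u)$ and $\delta=\delta_0+ne$, and it changes neither $d(u,\Lambda)$ nor $d(u,L)$. Call the new lattice $L'$.

The number $d(s',L')$ divides $\varepsilon r_j'\wedge s-ne$. By \eqref{e.div}, it also divides
\[
(B-\varepsilon r_j'\wedge s)\cdot\big((\varepsilon r_j'+u)\wedge s\big).
\]
By Lemma \ref{l.sieve}(a), it is small for most $(j,n)$, and then so is $\gcd(s')$.

The integer $F=s'\wedge(t+jw\eta,\eta)$ is affine in $j$, with slope $-\eta(w\eta'+n(N-A))$. Since $\gcd(W,N-A)$ is small, two applications of Lemma \ref{l.sieve}(a) show that $\gcd(W,F)$ is small for most $(j,n)$. Finally, $d(s',\Lambda_j)$ divides $\gcd(W,F)\,\eta\gcd(s')$.
\end{proof}

\begin{lemma}
The orbit contains a flexible presentation.
\end{lemma}

\begin{proof}
Lemma \ref{l.soft} gives a presentation as in Lemma \ref{l.flex}, with $0.6<A/N<0.7$. Apply Lemma \ref{l.flex} with $I=[1,\sqrt N]$. The new $B$ runs through a progression of difference $e$. Count divisors as in the proof of Lemma \ref{l.sieve}, and sum over $i$ and $j$. We find that all but $o(|I|)$ values of $n$ satisfy
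\[
\gcd(B+i,N+j)\leq eK(1+|i|)^2(1+|j|)^2\qquad\text{for all } |i|,|j|\leq N^{1/10}.
\]
Fix such an $n$ for which the four divisors are small. Then apply the reflected version of Lemma \ref{l.flex} with $I=[1,K]$. This keeps $B$ and makes $\delta$ small. Altogether, $A$ has changed by $o(N)$.
\end{proof}

\begin{proof}[Proof of (S1) and (S2)]
Prescribe modulo $M$ a change of basis in $\Lambda$, followed by a left slide. Use coordinates in which $u=(m,0)$, $s=(s_x,s_y)$ and $\Lambda=\langle(W,0),(t,\eta)\rangle$.

Let $W'$ be the least common multiple of the lengths \eqref{e.len}. We have $\gcd(A,B+je)=\gcd(A,N-\delta+je)$, so $G=\gcd(W,W')$ is small. Apply Lemma \ref{l.shear} with $Q=MG$. We take $r^0$ as prescribed modulo $M$. At the other primes $p\mid G$, we take $r^0\wedge s\not\equiv0$, which is possible since $p\nmid d(s,\Lambda)$. Put
\[
R=A(B-1)\prod_{|j|\leq10}(N+j).
\]
By Lemma \ref{l.sieve}, choose a small $b>MQ'K^2s_y$ in its class, coprime to $R$ outside $Q$. Then choose $x$ in its class so that $r=(x,b\eta)$ satisfies $0<r\wedge s\leq Q'Ks_y$, and so that $(x,b)$ and $(r\wedge s,R)$ are coprime pairs outside $Q$. The sieve applies to $r\wedge s=xs_y-b\eta s_x$ because $\gcd(s)$ and $\eta$ are $M$-numbers. By the choice of $r^0$, the integers $r\wedge s$ and $R$ are even coprime outside $M$.

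As $\gcd(MW,W')$ divides $Q$, the shear in Lemma \ref{l.shear} can be taken divisible by $W'$. It then changes only $\Lambda$, and $r$ becomes the prescribed basis vector modulo $M$. The left slide with parameter $n$ is allowed for $0<n\leq MK$, and it changes $\delta$ and $A$ by small amounts. We check the four divisors.
\begin{itemize}
\item $d(s,L)$ does not change.
\item $d(s,\Lambda')$ divides the small number $r\wedge s$. A prime $p\nmid M$ dividing it would divide $A'=A-n\,r\wedge s$ by \eqref{e.div}, hence also $A$. This has been excluded.
\item $d(u',\Lambda')$ and $d(u',L)$ are gcds of affine functions of $n$. At $n=0$ they are small $M$-numbers, hence so are their contents. By \eqref{e.div}, they divide the fixed integer $(A-u\wedge r)\,B\,(u\wedge(r+s))$.
\end{itemize}
Moreover, $A'+i$ and $\delta'$ are affine in $n$, with slope $\pm r\wedge s$ coprime to $R$ outside $M$. Lemma \ref{l.sieve} thus gives an $n$ in the prescribed class such that the new presentation is $M$-flexible, and such that $\gcd(A'+i,N+j)$ and $\gcd(\delta',B-1)$ are $M$-numbers for $|i|,|j|\leq10$.

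Together with the reflected argument, this proves (S1). For (S2), perform a right step and then a left step, both trivial modulo $M$. The first one takes care of $\gcd(B,N+j)$, and the second one does not change $B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.main} for $\cH^{hyp}(4)$]
Consider the row of Table \ref{tab} corresponding to the type. Choose integers $A^\circ,B^\circ$ with sum $N-1$ and with the parities of that row, such that $4\nmid A^\circ$ and $8\nmid B^\circ$. Modulo $2^7$, let $\mathbf x^\circ$ be given by the formulas of that row for these areas. Modulo an odd $p\leq P_0$, let $\mathbf x^\circ$ have $\delta=1$ and $A\not\equiv0,3,N-1$.

Apply Lemma \ref{l.reach}. In the resulting presentation:
\begin{itemize}
\item $u$ and $s$ are primitive, and $\delta\equiv1$ modulo $q_0$;
\item the four divisors belong to $\{1,2,4\}$;
\item no odd $p\leq P_0$ divides $AB(B+\delta-1)$;
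\item no $p>P_0$ divides a number in \eqref{e.good}.
\end{itemize}
We will use the following consequence of \eqref{e.len} and the Chinese remainder theorem, together with its reflection.
\begin{itemize}
\item[$(*)$] Suppose that $u$ is primitive, that $d(u,\Lambda)$ is a power of $2$, and that $A$ has no odd prime factor in common with the lengths \eqref{e.len}. Then, within the orbit, $\Lambda$ can be replaced by any lattice $\tilde\Lambda$ with the same index and the same $2$-part such that $d(u,\tilde\Lambda)$ is a power of $2$. The data $u,s,L$ do not change.
\end{itemize}

We first reach $\delta=1$. Let $e=d(u,L)$, and take $r^0\in L$ with $u\wedge r^0=e$. Among the vectors $r'=r^0+4ju$, choose one with $0<r'\wedge s<B$ such that
\[
\gcd(r'\wedge s,\,B)\quad\text{and}\quad\gcd(r'\wedge s+\delta-1,\,B+\delta-1)\quad\text{are powers of }2 .
\]
Lemma \ref{l.sieve} allows this. Indeed, the slope in $j$ is $4\delta$. An odd prime dividing $\delta$ does not divide $B-1$. Nor does it divide $r^0\wedge s$, since $s$ is a non-zero multiple of $u$ modulo that prime.

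The reflection of $(*)$ applies, thanks to the conditions on $\gcd(B,N+j)$. So we may change the odd part of $L$ to contain $r'$. Then $r'$ is a primitive vector of $L$, because $u\wedge r'=e=d(u,L)$. Apply the right slide with $n=(1-\delta)/e$. It gives $\delta=1$, and it keeps $A$, $\Lambda$ and $d(u,L)$. It keeps $s$ modulo $32$ and the $2$-part of $L$, since $32\mid n$. By the choice of $r'$, the new $d(s,L)$ is a power of $2$.

Now use coordinates in which $u=(1,0)$ and $s=(0,1)$. We have $A\equiv A^\circ$ and $B\equiv B^\circ$ modulo $2^7$. So the $2$-parts of $\Lambda$ and $L$ are those prescribed by our row for the actual areas $A$ and $B$. Since $B=N-1-A$, the conditions on $\gcd(A+i,N+j)$ give the coprimality required by $(*)$ and by its reflection. We apply $(*)$ three times:
\begin{itemize}
\item to $\Lambda$, putting $(1,1)$ in its odd part, so that $d(s,\Lambda)\in\{1,2,4\}$;
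\item to $L$, making it the lattice of the model;
\item to $\Lambda$ again, making it the lattice of the model.
\end{itemize}

In rows 1--4 we have $A>N/2+1$, so we have reached Model I. In rows 5, 6 and 7, the gcd in \eqref{e.II} divides $\gcd(A-2,N-3)$, $\gcd(A-3,N-5)$ and $\gcd(A-4,N-5)$ respectively. So it has no prime factor above $P_0$. It is odd, and it has no odd prime factor up to $P_0$ by the choice of $\mathbf x^\circ$. Thus we have reached Model II.
\end{proof}

\section{Arithmeticity of the Kontsevich--Zorich groups}\label{s.arith}

\subsection{Zariski density and the proof of Theorem \ref{t.B}}
We use two general results. By \cite{EMM}, $\cH$ contains only countably many affine invariant submanifolds, and a sequence of Teichm\"uller curves which eventually leaves each proper one equidistributes in $\cH$. By Eskin--Filip--Wright \cite[Corollary 1.4]{EFW}, along an equidistributing sequence of origamis, $\Gamma(X)$ is eventually Zariski dense in $Sp(2g-2)$.

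Suppose that Theorem \ref{t.B} fails. Then there is an equidistributing sequence of origamis for which $\Gamma(X)$ has infinite index in $Sp(H_1^{(0)}(X,\Z))$. These groups are eventually Zariski dense. By Proposition \ref{p.main}, infinitely many of the orbits contain a model. Lemmas \ref{l.SV}, \ref{l.two} and \ref{l.long} then show that the index is finite, a contradiction. \qed

\begin{proof}[Proof of Corollary \ref{c.C}]
Let $X$ lie in a proper affine invariant submanifold which is not a closed orbit. As there is only one zero, the tangent space of this submanifold lies strictly between the tautological plane and $H^1(X,\R)$. It is invariant under a finite-index subgroup of the affine group, so $\Gamma(X)$ is not Zariski dense. The finitely many closed orbits in Theorem \ref{t.B} contain only finitely many reduced origamis.
\end{proof}

\subsection{The Prym locus and the proof of Theorem \ref{t.A}}
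By Nguyen--Wright \cite{NW} and Aulicino--Nguyen--Wright \cite{ANW}, the only proper affine invariant submanifold of a component of $\cH(4)$ which is not a closed orbit is the Prym locus. It consists of the surfaces having an involution $\iota$ of derivative $-\mathrm{Id}$ with a quotient of genus one. So Theorem \ref{t.A} follows from Theorem \ref{t.B} and the next statement.

\begin{proposition}
If $X$ is an origami in the Prym locus with $N\geq9$ squares, then $\Gamma(X)$ is commensurable to $SL(2,\Z)\times SL(2,\Z)$.
\end{proposition}

\begin{proof}
By Lanneau--Nguyen \cite{LN}, these origamis form two orbits if $N\equiv2$ modulo $4$, and one orbit otherwise.\footnote{The count in \cite[Theorem 1.1]{LN} is by discriminant. An even discriminant $d^2$ gives one orbit, with $d$ squares. An odd one gives two orbits, with $d$ and $2d$ squares.} So it suffices to treat one origami in each orbit.

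The eigenspaces of $\iota$ split $H_1^{(0)}$ into two planes $H^\pm$, and $\Gamma\subset SL(H^+)\times SL(H^-)$. Let $\Gamma^\pm$ be the projections of $\Gamma$, and put $\Delta^\pm=\Gamma\cap SL(H^\pm)$, a normal subgroup of $\Gamma^\pm$. Our representatives have three vertical cylinders, so the vertical multitwist acts non-trivially on both planes. The period maps of $H^\pm$ are therefore non-constant maps from the Teichm\"uller curve to modular curves. As in M\"oller's argument \cite[Appendix B]{B+}, it follows that $\Gamma^\pm$ are lattices. It remains to show that $\Delta^+$ or $\Delta^-$ is a lattice.

We record one computation. Suppose that a direction has exactly two strips, with cores $\beta_1,\beta_2$. The involution exchanges them, since it has only four fixed points. Twisting once in each strip gives
\begin{equation}\label{e.swap}
\exp\big(\tfrac12(\beta_1-\beta_2)^2\big)\in\Delta^+ .
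\end{equation}

Let $X_N$ be given by the permutations $(1,2,\dots,N)$ and $(1,2)(3,4)$. It lies in the Prym locus, with $\iota$ acting on the squares by $i\mapsto5-i$. It is a surface as in \S\ref{ss.long}, with $a_i=w_i=2$. We have $z=n_1-n_2\in H^+$ and $\ell=n_1+n_2\in H^-$. Put $T_+=\exp(z^2/2)$ and $T_-=\exp(\ell^2/2N)$. Formula \eqref{e.long} with $(t,j)=(2,1)$ and $(1,2)$ gives
\[
T_+T_-^{N-4}\in\Gamma,\qquad T_+T_-^{N-8}\in\Gamma .
\]
Hence $T_+\in\Gamma^+$ and $T_\pm^4\in\Delta^\pm$.

\emph{$N$ odd.} Then $T_-\in\Gamma^-$. The direction $(1,1)$ has two cylinders of area $1$, exchanged by $\iota$, and one strip of length $N-2$. Let $\gamma$ be the sum of the cores of the first two. The multitwist acts on $H^-$ as $T'=\exp(\frac N2(\gamma^0)^2)$, and $\langle\ell,\gamma\rangle=\pm2$. So the number $\kappa$ of Lemma \ref{l.SV} equals $1$, and $T_-,T'$ generate a conjugate of $SL(2,\Z)$. In this group, the normal closure of $T_-^4$ has finite index. Thus $\Delta^-$ is a lattice.

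\emph{$N$ even.} The direction $(2,1)$ has two strips. Their cores $\beta_1,\beta_2$ pass through the bottom sides of the squares $\{1,4,6,\dots,N\}$ and $\{2,3,5,\dots,N-1\}$. They meet the two vertical cylinders over $J$ respectively $(3,1)$ and $(1,3)$ times. So $\langle z,\beta_1-\beta_2\rangle=\pm4$. Hence $T_+$ and the element \eqref{e.swap} have $\kappa=4$, and they generate a lattice in $\Gamma^+$. This lattice meets $\Delta^+$ in a subgroup of index at most $4$.

\emph{The second orbit for $N\equiv2$ modulo $4$.} Take the torus $\R^2/\langle(2,0),(0,\frac{N-2}2)\rangle$. Cut two consecutive vertical slits of length $1$, and insert a cylinder of area $1$ in each. The rotation by $\pi$ about the common endpoint of the slits is a Prym involution. This origami has an even number of strips both horizontally and vertically, so its two permutations are even. Therefore it is not in the orbit of $X_N$.

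Each of the directions $(1,1)$ and $(1,-1)$ has two strips, one through each slit. Call their cores $\beta_i$ and $\beta_i'$. In the torus, all four intersection numbers $\langle\beta_i,\beta_j'\rangle$ agree, and each inserted cylinder adds two intersections to the pair passing through it. So $\langle\beta_1-\beta_2,\beta_1'-\beta_2'\rangle=\pm4$. The two elements \eqref{e.swap} have $\kappa=4$, and they generate a lattice in $\Delta^+$.
\end{proof}

\subsection{Final comments}
Hubert and Matheus \cite{HM} suggested looking for thin groups among origamis whose affine group acts faithfully on $H_1^{(0)}$. The arithmetic groups in Theorem \ref{t.A} contain $\Z^2$, whereas Veech groups of origamis are virtually free. So this action is faithful for at most finitely many origamis in $\cH(4)$.

The exceptional set is not effective because Section \ref{s.search} relies on \cite{EMM}. An equidistribution theorem with a rate is the natural tool for bounding it.

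We have not treated the even and hyperelliptic components of $\cH(2g-2)$ for $g\geq4$, nor strata with several zeros. The hyperelliptic case seems to need a new idea. When the Weierstrass points are spread evenly over the $2$-torsion points of the torus, every direction has at least about $g/2$ cylinders. For large $g$, the models of Section \ref{s.models} are then not available.

\end{document}
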